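\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\clip}{\mathrm{clip}}

\title{Halving the variance of the Gaussian mechanism:\\
the exact minimax constant for private high-dimensional sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting queries, means and gradients are usually released under
$(\eps,\delta)$-differential privacy by adding Gaussian noise to a sum of bounded vectors.
For small $\delta$ this costs a variance of $2\log(1/\delta)/\eps^2$ per coordinate.
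This is known to be optimal up to a constant factor, and in high dimension it cannot be
improved by any other data-independent noise.
Whether the Gaussian mechanism is asymptotically optimal among all mechanisms has remained open.
Here we show that it is not, and we find the optimal constant.
For fixed $\eps$, $\delta\to0$ and at most $n$ records with
$\log n/\log(1/\delta)\to\kappa\in[0,1]$, the factor $2$ can be replaced by
$1+\sqrt{\kappa(2-\kappa)}$ in every dimension $d$.
We first construct a mechanism that attains this variance by changing a Gaussian law by a
vanishing amount in total variation.
We then prove a matching lower bound for all mechanisms with a tracing attack on Markov chains
of records.
The bounds match when $\log(1/\delta)\ll d\le\delta^{-o(1)}$ and $n\gg d\log d\,\log(1/\delta)$,
and the lower bound already holds for one-way marginals.
In particular, when $\delta$ is negligible in $n$, the minimax variance in this range is
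asymptotically half that of the Gaussian mechanism.
\end{abstract}

\section{Introduction}

Many analyses of sensitive data reduce to summing one bounded vector per individual.
Examples are tables of counts, sample means and the gradients used to train a model.
Differential privacy \citep{dwork2006calibrating} limits what a released sum may reveal about
any individual, through two parameters $\eps$ and $\delta$.
The parameter $\delta$ has to be much smaller than $1/n$ for a data set of $n$ records, since
otherwise a mechanism may publish a few records outright.

The standard way to release such a sum is the Gaussian mechanism \citep{dwork2006our}.
For records of norm at most one, fixed $\eps$ and $\delta\to0$, the exact calibration of
\citet{balle2018improving} gives a variance of $(2+o(1))\log(1/\delta)/\eps^2$ per coordinate.
Two lines of work ask whether this can be improved in high dimension.

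The first allows all mechanisms but loses constant factors.
\citet{bun2014fingerprinting} obtain the dependence on the dimension from fingerprinting codes.
\citet{steinke2015between} add the factor $\log(1/\delta)$ by repeating records and applying
group privacy, and \citet{cai2021cost} give statistical versions.
\citet{nikolov2023general} show that Gaussian noise is nearly optimal for unbiased estimation
over general domains.

The second keeps the constant but restricts the mechanism.
\citet{dong2021central} prove a central limit theorem for a class of additive noises.
\citet{wei2026asymptotic} ask whether the Gaussian mechanism is optimal in high dimensions.
They prove that, for fixed small $\delta$ and growing dimension, it is asymptotically optimal
among all mechanisms that add data-independent noise.
General mechanisms can be reduced to data-independent ones
\citep{bhaskara2012unconditional,edmonds2020power}, but the reduction needs very large data sets,
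whereas here $n<1/\delta$.
To our knowledge, the leading constant over all mechanisms has not been determined, and no
mechanism was known to improve on the Gaussian constant in high dimension.

Here we determine this constant and find that the Gaussian mechanism does not attain it.
If $\log n/\log(1/\delta)\to\kappa\le1$, the minimax variance per coordinate is
\[
\big(1+\sqrt{\kappa(2-\kappa)}+o(1)\big)\frac{\log(1/\delta)}{\eps^2},
\]
under the conditions on the dimension given in Theorem~\ref{thm:main}.
The upper bound needs no condition on the dimension.
Hence the Gaussian mechanism is suboptimal whenever $\delta\le n^{-b}$ for a fixed $b>1$, and it
loses a factor two when $\delta$ is smaller than every power of $1/n$.
The gain comes from an asymmetry.
A data set has a huge number of neighbours with one record more, but at most $n$ neighbours
with one record less, and the mechanism knows those.

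The paper is organised as follows.
Section~\ref{sec:method} states the results and describes the mechanism and the attack.
Section~\ref{sec:examples} applies them to one-way marginals, general linear queries and data
sets of fixed size.
Section~\ref{sec:discussion} discusses their scope.
Complete proofs are given in Appendices~\ref{ap:upper} and~\ref{ap:lower}.

\section{Method}\label{sec:method}

Let $\mathbb{B}$ be the closed Euclidean unit ball of $\R^d$, and let
$\mathbb{H}=\{\pm d^{-1/2}\}^d\subset\mathbb{B}$.
A data set $D$ is a multiset of at most $n$ records from a domain
$\mc{X}\in\{\mathbb{B},\mathbb{H}\}$.
We write $D+x$ and $D-x$ for adding and removing one record, and $f(D)=\sum_{x\in D}x$ for the
sum to be released.
A mechanism $M$ is $(\eps,\delta)$-differentially private if
\[
\P(M(D)\in A)\le e^{\eps}\,\P(M(D')\in A)+\delta
\]
for all Borel sets $A$ and all data sets $D,D'$ that differ by adding or removing one record.
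The minimax error per coordinate is
\[
R(\mc{X})=\inf_M\,\sup_{|D|\le n}\ \frac1d\,\E\,|M(D)-f(D)|^2,
\]
where $|\cdot|$ is the Euclidean norm and the infimum is over all $(\eps,\delta)$-differentially
private mechanisms.
They may be biased and may depend on the data in any way.
Clearly $R(\mathbb{H})\le R(\mathbb{B})$.

Throughout, $L=\log(1/\delta)$.
In asymptotic statements $\eps>0$ is fixed, $\delta\to0$, and $n$ and $d$ depend on $\delta$.
Define
\begin{equation}\label{eq:c}
c(\kappa)=1+\sqrt{\kappa(2-\kappa)}\quad(0\le\kappa\le1),\qquad
c(\kappa)=2\quad(1\le\kappa\le\infty).
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that $d/L\to\infty$, $\log d=o(L)$, $n/(dL\log d)\to\infty$ and
$\log n/L\to\kappa\in[0,\infty]$. Then, for both $\mc{X}=\mathbb{B}$ and $\mc{X}=\mathbb{H}$,
\[
R(\mc{X})=\big(c(\kappa)+o(1)\big)\frac{\log(1/\delta)}{\eps^2}.
\]
\end{theorem}

For $\kappa=0$ the condition $\log d=o(L)$ follows from the others.
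Theorem~\ref{thm:main} is the combination of Theorems~\ref{thm:upper} and~\ref{thm:lower} below.

\subsection{A data-dependent correction of the Gaussian mechanism}\label{sec:mech}

Let $\varphi$ be the standard normal density on $\R^d$.
Fix $\mu>0$ and $0\le a<\theta$, and put
\begin{equation}\label{eq:param}
\sigma=\frac1\mu,\qquad \eps_0=\mu\theta+\frac{\mu^2}{2},\qquad
\delta_0=\exp\Big(-\frac{\theta^2}{2}-\frac{(\theta-a)^2}{2}\Big),\qquad
\tau=ne^{-a^2/2}.
\end{equation}
Measured in units of $\sigma$, the Gaussian mechanism has density
$p_D(y)=\varphi(y-\mu f(D))$.
Its privacy loss for a record of norm one is normal with mean $\mu^2/2$ and variance $\mu^2$.
It is therefore $(\eps_0,e^{-\theta^2/2})$-differentially private.
Our aim is to gain the second factor of $\delta_0$.

We modify $p_D$ in two steps. First we raise it to
\begin{equation}\label{eq:h}
h_D(y)=\max_{S\subseteq D}\ e^{-\eps_0|S|}\,p_{D-S}(y),
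\end{equation}
so that adding a record cannot decrease it by more than a factor $e^{\eps_0}$.
Then we lower it recursively, by setting $q_\emptyset=h_\emptyset$ and
\begin{equation}\label{eq:q}
q_D(y)=\min\Big\{h_D(y),\ \min_{x\in D}\big[e^{\eps_0}q_{D-x}(y)+\delta_0\,h_D(y-\theta x)\big]\Big\}.
\end{equation}
The mechanism outputs $M(D)=\sigma Y$, where $Y$ has density proportional to $q_D$.

Recursions over subsets of the data have been used to reduce the sensitivity of a statistic
\citep{chen2013recursive,cummings2020individual}.
Envelopes of densities like \eqref{eq:h} were used by \citet{borgs2018private} to extend private
mechanisms.
The new ingredient is the last term of \eqref{eq:q}.
It spends the allowance $\delta_0$ on a copy of the density that is shifted by $\theta$ in the
direction of the record $x$.

\begin{theorem}\label{thm:finite}
Suppose $\tau<1$, and let $\omega=e^{\mu\tau}/(1-\tau)$ and $\gamma=\mu(\theta-a)$.
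In every dimension, $M$ is $(\eps_0+\log\omega,\ \omega\delta_0)$-differentially private on data
sets of at most $n$ records from $\mathbb{B}$. For each such data set,
\begin{equation}\label{eq:KL}
\KL\big(M(D)\,\|\,\mc{N}(f(D),\sigma^2I_d)\big)\le
\frac{1}{1-\tau}\Big(\tau+e^{\mu\tau}\sqrt{e^{2\mu\tau}-1}\,\sum_{k\ge1}ke^{-\gamma k/2}\Big).
\end{equation}
\end{theorem}

The reason that the recursion changes so little is as follows.
Unrolling \eqref{eq:q} amounts to removing records one by one.
Each removal earns a factor $e^{\eps_0}$ and moves the centre of the Gaussian.
The move costs more than it earns only if the current residual has inner product above $\theta$
with the next record.
For a typical output these inner products start below $a$, and they grow by at most $\mu$ per
step.
A factor $e^{(\theta-a)^2/2}$ has therefore been earned before the first costly step.
At that step the shifted term supplies a further factor $e^{\theta^2/2}$.
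Together the two factors pay for $\delta_0$.

Taking $a$ just above $\sqrt{2\log n}$ and solving $\delta_0\approx\delta$ for $\theta$ gives the
upper bound.

\begin{theorem}\label{thm:upper}
Let $d$ be arbitrary and suppose that $\limsup\log n/L\le\kappa$.
There are $(\eps,\delta)$-differentially private mechanisms $M$ on $\mathbb{B}$, and
$\sigma^2=(c(\kappa)+o(1))L/\eps^2$, such that for every data set $D$ we can write
\begin{equation}\label{eq:coupling}
M(D)=f(D)+\sigma(G+\Delta),\qquad G\sim\mc{N}(0,I_d),\qquad \E|\Delta|^2=o(1),
\end{equation}
uniformly in $D$ and $d$.
The Kullback--Leibler divergence of $M(D)$ from $\mc{N}(f(D),\sigma^2I_d)$ also tends to zero
uniformly.
In particular, $R(\mathbb{B})\le(c(\kappa)+o(1))L/\eps^2$.
\end{theorem}

\subsection{A matching lower bound from Markov chains of records}\label{sec:attack}

Next we show that no mechanism does better, even for binary records.

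\begin{theorem}\label{thm:lower}
Suppose that $d/L\to\infty$, $n/(dL\log d)\to\infty$ and
$\liminf L^{-1}\log\big(n/(d\log d)\big)\ge\kappa$. Then
\[
R(\mathbb{H})\ge\big(c(\kappa)-o(1)\big)L/\eps^2 .
\]
\end{theorem}

As in the tracing attack of \citet{dwork2015robust}, we test for the presence of records through
their inner products with the output.
The test involves only $O(L)$ linear forms in $d$ independent coordinates.
After the output is clipped, no coordinate dominates, and these forms have the tails of Gaussian
variables with the same variances.

\citet{steinke2015between} use groups of identical records.
We instead use groups that start with identical records and then continue as a Markov chain.
The correlation of the chain is tuned so that the inner product of the residual with the next
record stays just above $\theta$.
This is the worst case for the mechanism of Section~\ref{sec:mech}.

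We also need a refinement of group privacy.
Each time a record is removed, the additive term $\delta$ is multiplied by the conditional
probability that the test succeeds given the remaining records.
Along the chain this probability falls faster than the factor $e^{\eps}$ accumulates.

Finally, the number of groups is much larger than $d$.
Their projections then look Gaussian in all directions at once, as in the projection pursuit
results of \citet{bickel2018projection}.
So, whatever the mechanism does, a fraction of about $e^{-a^2/2}$ of the groups start with inner
product $a$. This produces the dependence on $\kappa$.

\section{Examples}\label{sec:examples}

\subsection{One-way marginals}

Records in $\{\pm1\}^d$ are records in $\mathbb{H}$ scaled by $\sqrt d$.
Under the conditions of Theorem~\ref{thm:main}, the minimax mean squared error per count for the
$d$ one-way marginals is thus $(c(\kappa)+o(1))\,d\log(1/\delta)/\eps^2$.
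We consider two choices of $\delta$:
\begin{enumerate}[label=\roman*),noitemsep]
\item negligible $\delta=n^{-\omega(1)}$, with $L\ll d$ and $dL\log d\ll n$.
An example is $\delta=e^{-\log^2n}$ with $d=\lfloor\sqrt n\rfloor$.
The minimax error is $(1+o(1))\,d\log(1/\delta)/\eps^2$, half that of the Gaussian mechanism;
\item polynomial $\delta=n^{-b}$ for a fixed $b\ge1$, with $\log n\ll d\le n^{o(1)}$.
The minimax error is $(b+\sqrt{2b-1}+o(1))\,d\log n/\eps^2$, against
$(2b+o(1))\,d\log n/\eps^2$ for the Gaussian mechanism.
\end{enumerate}
Table~\ref{tab:const} lists some values.

\begin{table}[h]
\centering
\begin{tabular}{lcccccc}
\hline
$\delta$ & $n^{-1}$ & $n^{-2}$ & $n^{-5}$ & $n^{-13}$ & $n^{-25}$ & $n^{-\omega(1)}$\\
\hline
Gaussian mechanism & 2 & 2 & 2 & 2 & 2 & 2\\
Minimax & 2 & 1.87 & 1.60 & 1.38 & 1.28 & 1\\
\hline
\end{tabular}
\caption{Limiting error per count, in units of $d\log(1/\delta)/\eps^2$.}
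\label{tab:const}
\end{table}

\subsection{General linear queries}

Factorisation mechanisms write a workload as $W=TA$, where the columns of $A$ lie in $\mathbb{B}$.
They release the sum of the columns selected by the data with Gaussian noise, and then apply $T$
\citep{edmonds2020power}.
If we use Theorem~\ref{thm:upper} for the release, then \eqref{eq:coupling} and
$\|T\|_{\mathrm{op}}\le\|T\|_F$ give
\[
\E\,|T(M(D)-f(D))|^2\le\big(c(\kappa)+o(1)\big)\,\|T\|_F^2\,L/\eps^2 .
\]
The mean squared error of every Gaussian factorisation mechanism can therefore be multiplied by
$c(\kappa)/2+o(1)$.

\subsection{Data sets of fixed size}

Suppose that all data sets have exactly $n$ records from $\mathbb{B}$, and that neighbours differ
by replacing one record.
The sensitivity is then $2$, and the Gaussian mechanism has variance $(8+o(1))L/\eps^2$.
A replacement is a removal followed by an addition.
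Hence Theorem~\ref{thm:upper} with parameters $(\eps/2,\delta/(1+e^{\eps/2}))$ gives an
$(\eps,\delta)$-differentially private mechanism with variance $(4c(\kappa)+o(1))L/\eps^2$.
The relative improvement is the same.

\section{Discussion}\label{sec:discussion}

We have found the leading constant of the minimax error for private sums, over all mechanisms,
in the range of Theorem~\ref{thm:main}.
The Gaussian mechanism attains it only if $n\ge\delta^{-1+o(1)}$.

This is consistent with the optimality of Gaussian noise among data-independent noises
\citep{wei2026asymptotic}.
Such a noise is equally private and equally accurate for all $n$, so it corresponds to
$\kappa=\infty$.
Data dependence is thus necessary for the improvement, although by Theorem~\ref{thm:upper} it only
has to change the output law by $o(1)$ in total variation.

The results are statistical rather than computational.
Direct evaluation of \eqref{eq:q} visits all subsets of the data, and we do not know an efficient
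sampler.
The comparison is also asymptotic. For moderate $\delta$, lower-order terms may outweigh the gain.

Outside the range of Theorem~\ref{thm:main}, the upper bound remains valid but we have not shown
that it is sharp.
When $\log d$ is comparable to $L$, the upper bound involves $\log n$ and the lower bound
$\log(n/d)$.
When $n<d$, Theorem~\ref{thm:lower} does not apply.
The exact constants in these two cases, and under replacement of a record, remain open.

\newpage
\appendix
\section*{Appendix}
\numberwithin{equation}{section}

\section{Details for the upper bound}\label{ap:upper}

We use the parameters in \eqref{eq:param}, and $G$ denotes a standard normal vector in $\R^d$.
We need one published result, the inequality of \citet{talagrand1996transportation}: for every
probability measure $\nu$ on $\R^d$ there is a coupling of $V\sim\nu$ and $G$ with
\begin{equation}\label{eq:T2}
\E|V-G|^2\le2\,\KL\big(\nu\,\|\,\mc{N}(0,I_d)\big).
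\end{equation}

\subsection{Comparison of neighbouring data sets}

\begin{lemma}\label{lem:neigh}
For all $D$, $x$ and $y$,
\[
e^{-\eps_0}q_D(y)\le q_{D+x}(y)\le e^{\eps_0}q_D(y)+\delta_0\,h_{D+x}(y-\theta x).
\]
\end{lemma}

\begin{proof}
The second inequality is part of the definition \eqref{eq:q}.
For the first, taking the subsets $S+x$ in \eqref{eq:h} shows that
$h_{D+x}\ge e^{-\eps_0}h_D$ everywhere.
We use induction on $|D|$ and bound each term in the minimum that defines $q_{D+x}(y)$.
The first term satisfies $h_{D+x}(y)\ge e^{-\eps_0}h_D(y)\ge e^{-\eps_0}q_D(y)$.
The term for $x$ is at least $e^{\eps_0}q_D(y)$.
The term for any other record $x'\in D$ is, by the induction hypothesis for $D-x'$,
\[
e^{\eps_0}q_{D-x'+x}(y)+\delta_0h_{D+x}(y-\theta x')
\ge e^{-\eps_0}\big[e^{\eps_0}q_{D-x'}(y)+\delta_0h_D(y-\theta x')\big]
\ge e^{-\eps_0}q_D(y).
\]
For $D=\emptyset$ there are no terms of the last kind, which starts the induction.
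\end{proof}

\subsection{The recursion does not lower the density at typical outputs}

\begin{lemma}\label{lem:typical}
Let $z=y-\mu f(D)$. If $\ip{z}{x}\le a$ for all $x\in D$, then $q_D(y)\ge p_D(y)$.
\end{lemma}

\begin{proof}
Start with $D_0=D$.
If $q_{D_j}(y)=h_{D_j}(y)$, stop and set $J=j$.
Otherwise let $x_{j+1}\in D_j$ attain the inner minimum in \eqref{eq:q}, and put
$D_{j+1}=D_j-x_{j+1}$.
The process stops at the latest at the empty set.
Put $w_j=y-\mu f(D_j)=z+\mu(x_1+\dots+x_j)$.
Since $h_{D_j}\ge p_{D_j}$,
\begin{align}
q_D(y)&=e^{J\eps_0}h_{D_J}(y)+\delta_0\sum_{j<J}e^{j\eps_0}h_{D_j}(y-\theta x_{j+1})\nonumber\\
&\ge e^{J\eps_0}\varphi(w_J)+\delta_0\sum_{j<J}e^{j\eps_0}\varphi(w_j-\theta x_{j+1}).
\label{eq:unroll}
\end{align}
Define $\Gamma_j$ by $e^{j\eps_0}\varphi(w_j)=e^{\Gamma_j}\varphi(z)$, and let
$t_j=\ip{w_j}{x_{j+1}}$ for $j<J$.
Then $\Gamma_0=0$ and
\[
t_j\le a+\mu j,\qquad
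\Gamma_{j+1}-\Gamma_j=\eps_0-\mu t_j-\tfrac12\mu^2|x_{j+1}|^2\ge\mu(\theta-t_j).
\]
If $t_j\le\theta$ for all $j<J$, then $\Gamma_J\ge0$.
The first term of \eqref{eq:unroll} is then at least $\varphi(z)=p_D(y)$.

Otherwise let $j$ be the first index with $t_j>\theta$.
For $i<j$ we have $\theta-t_i\ge(\theta-a-\mu i)_+$.
For $i\ge j$ we have $(\theta-a-\mu i)_+=0$, because $a+\mu j\ge t_j>\theta$. Hence
\[
\Gamma_j\ge\mu\sum_{i\ge0}(\theta-a-\mu i)_+\ge\int_0^\infty(\theta-a-u)_+\,du
=\frac{(\theta-a)^2}{2}.
\]
Moreover,
\[
\varphi(w_j-\theta x_{j+1})=\varphi(w_j)\exp\big(\theta t_j-\tfrac12\theta^2|x_{j+1}|^2\big)
\ge\varphi(w_j)\,e^{\theta^2/2}.
\]
So the $j$th term of the sum in \eqref{eq:unroll}, with its factor $\delta_0$, is at least
$\delta_0\,e^{(\theta-a)^2/2+\theta^2/2}\varphi(z)=p_D(y)$.
\end{proof}

\subsection{Mass and entropy of the envelope}

The next lemma is a form of the exponential bound of \citet{vitale1996wills}.
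We derive it from \eqref{eq:T2} by the duality argument of \citet{bobkov1999exponential}.

\begin{lemma}\label{lem:wills}
For finitely many pairs $(v_l,b_l)\in\R^d\times\R$,
\[
\E\exp\Big(\max_l\big[\ip{G}{v_l}-\tfrac12|v_l|^2+b_l\big]\Big)
\le\exp\Big(\E\max_l\big[\ip{G}{v_l}+b_l\big]\Big).
\]
\end{lemma}

\begin{proof}
Write $\Psi(G)$ and $F(G)$ for the maxima on the left and on the right.
Since $\ip{z-u}{v}-|v|^2/2\le|z-u|^2/2$, we have $\Psi(z)\le F(u)+|z-u|^2/2$ for all $z,u$.
Let $\nu$ have density proportional to $e^{\Psi}\varphi$, and take the coupling in
\eqref{eq:T2}. Then
\[
\log\E e^{\Psi(G)}=\E\Psi(V)-\KL\big(\nu\,\|\,\mc{N}(0,I_d)\big)\le\E F(G).\qedhere
\]
\end{proof}

Fix $D$ with $|D|\le n$.
With $z=y-\mu f(D)$ and $v_S=-\mu f(S)$ we can write $h_D(y)=\varphi(z)\Lambda(z)$, where
\[
\Lambda=\max_{0\le k\le|D|}\Lambda_k,\qquad
\Lambda_k(z)=\max_{S\subseteq D,\ |S|=k}\exp\big(\ip{z}{v_S}-\tfrac12|v_S|^2-\eps_0k\big).
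\]
Note that $\Lambda\ge\Lambda_0=1$.

\begin{lemma}\label{lem:mass}
We have $\E\Lambda(G)\le e^{\mu\tau}$ and
\[
\E\big[\Lambda(G)\log\Lambda(G)\big]\le e^{\mu\tau}\sqrt{e^{2\mu\tau}-1}\,\sum_{k\ge1}ke^{-\gamma k/2}.
\]
\end{lemma}

\begin{proof}
Let $\Xi=\sum_{x\in D}(-\ip{G}{x}-a)_+$.
Each summand has mean at most $\int_a^\infty\frac12e^{-u^2/2}\,du\le e^{-a^2/2}$, so
$\E\Xi\le\tau$.
For $|S|=k$ we have $\ip{G}{v_S}\le\mu(ak+\Xi)$, and therefore
\begin{equation}\label{eq:Xi}
\ip{G}{v_S}-\big(\eps_0-\tfrac12\mu^2\big)k\le\mu\Xi-\gamma k .
\end{equation}
Lemma~\ref{lem:wills} with the pairs $(v_S,-\eps_0|S|)$ gives the first claim.

Now let $k\ge1$ and $r=1+1/k\le2$.
For $|S|=k$ we have $r(r-1)|v_S|^2\le r\mu^2k$. Thus
\[
\Lambda_k(G)^r\le\max_{|S|=k}\exp\Big(\ip{G}{rv_S}-\tfrac12|rv_S|^2
-r\big(\eps_0-\tfrac12\mu^2\big)k\Big).
\]
We apply Lemma~\ref{lem:wills} and \eqref{eq:Xi} twice, the second time with the additional pair
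$(0,0)$. This gives
\[
\E\Lambda_k(G)^r\le e^{2\mu\tau-\gamma k},\qquad
\E\max\{1,\Lambda_k(G)^r\}\le e^{2\mu\tau}.
\]
So $\E(\Lambda_k(G)^r-1)_+$ is at most both $e^{2\mu\tau-\gamma k}$ and $e^{2\mu\tau}-1$, and hence
at most their geometric mean.
For $u\ge1$ we have $u\log u\le ku(u^{1/k}-1)\le k(u^r-1)$.
It follows that $\Lambda\log\Lambda\le\sum_{k\ge1}k\,(\Lambda_k^{1+1/k}-1)_+$, which gives the
second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

Let $I_D=\int q_D$ and $Q_D(A)=I_D^{-1}\int_Aq_D$.
Lemma~\ref{lem:typical} and a union bound give $I_D\ge1-\tau$.
Lemma~\ref{lem:mass} gives $I_D\le\int h_D\le e^{\mu\tau}$.
Integrating Lemma~\ref{lem:neigh} over $A$, we obtain for $|D|<n$
\[
Q_D(A)\le\omega e^{\eps_0}Q_{D+x}(A),\qquad
Q_{D+x}(A)\le\omega e^{\eps_0}Q_D(A)+\omega\delta_0 .
\]
This is the privacy claim.
Since $q_D\le h_D=p_D\Lambda$ and $\Lambda\ge1$,
\[
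\KL(Q_D\,\|\,p_D)=\frac1{I_D}\int q_D\log\frac{q_D}{p_D}-\log I_D
\le\frac{\E[\Lambda(G)\log\Lambda(G)]}{1-\tau}+\frac{\tau}{1-\tau}.
\]
Lemma~\ref{lem:mass} now gives \eqref{eq:KL}. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

For $\kappa\ge1$ use the Gaussian mechanism with $\theta=\sqrt{2L}$ and $\eps_0=\eps$.
For $\kappa<1$ set
\[
a^2=2\max\{\kappa L,\log n\}+2\sqrt L,\qquad
\theta=\frac{a+\sqrt{4\log(2/\delta)-a^2}}{2},
\]
and let $\mu>0$ solve $\mu\theta+\mu^2/2=\eps-1/L$.
Then $\theta^2+(\theta-a)^2=2\log(2/\delta)$, so $\delta_0=\delta/2$. Moreover,
\[
\frac{a^2}{L}\to2\kappa,\qquad
\frac{\theta^2}{L}\to\frac{\big(\sqrt{2\kappa}+\sqrt{4-2\kappa}\big)^2}{4}=c(\kappa)>2\kappa,\qquad
\mu\theta\to\eps,\qquad \tau\le e^{-\sqrt L}.
\]
Hence $a<\theta$ for small $\delta$, $\sigma^2=(c(\kappa)+o(1))L/\eps^2$, and $\gamma$ tends to a
positive constant.
Also $\log\omega=O(\tau)$, so eventually $\log\omega\le1/L$ and $\omega\le2$.
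By Theorem~\ref{thm:finite} the mechanism is $(\eps,\delta)$-differentially private, and the
right-hand side of \eqref{eq:KL} tends to zero.
Applying \eqref{eq:T2} to the law of $(M(D)-f(D))/\sigma$ gives \eqref{eq:coupling}.
Finally, $\E|G+\Delta|^2\le(\sqrt d+o(1))^2$. \qed

\section{Details for the lower bound}\label{ap:lower}

This appendix proves Theorem~\ref{thm:lower}. We may assume $\kappa\le1$.
Suppose that the theorem fails.
Then there is a constant $0<s<\sqrt{c(\kappa)}$ and, along a sequence $\delta\to0$, there are
$(\eps,\delta)$-differentially private mechanisms $M$ on $\mathbb{H}$ with
\begin{equation}\label{eq:risk}
\sup_{|D|\le n}\E|M(D)-f(D)|^2\le s^2dL/\eps^2 .
\end{equation}
All statements below are for sufficiently small $\delta$ along this sequence.

\subsection{Choice of parameters}

Fix $\vartheta$ with $s<\vartheta<\sqrt{c(\kappa)}$, and let
$\alpha_1=\min\{\vartheta,\sqrt{2\kappa}\}$. We claim that
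\[
(\vartheta-\alpha_1)\vartheta+\alpha_1^2/2<1 .
\]
If $\alpha_1=\vartheta$, this holds because $\vartheta^2<2$.
Otherwise, the function $u\mapsto(u-\sqrt{2\kappa})u+\kappa$ is increasing for $u\ge\sqrt{2\kappa}$
and equals $1$ at $u=\sqrt{c(\kappa)}$, which proves the claim.
By continuity we can fix constants $\alpha<\vartheta<t$, with $\alpha=0$ if $\kappa=0$ and
$0<\alpha<\sqrt{2\kappa}$ otherwise, such that
\begin{equation}\label{eq:gap}
\zeta:=1-(t-\alpha)\vartheta-\alpha^2/2>0 .
\end{equation}
Put $\lambda=\eps(t/\vartheta-1)>0$ and
\begin{gather*}
\sigma=\vartheta\sqrt L/\eps,\qquad \mu=1/\sigma,\qquad a=\alpha\sqrt L,\qquad
m_0=\big\lceil(t\sqrt L-a)/\mu\big\rceil,\\
T=a+\mu m_0,\qquad \rho=T/(T+\mu),\qquad m=m_0+\lceil L/\lambda\rceil .
\end{gather*}
Then $m=O(L)$, and
\begin{equation}\label{eq:m0}
m_0\eps\le(t-\alpha)\vartheta L+\eps,\qquad \mu T\ge\eps+\lambda .
\end{equation}
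Fix a constant $K$ with $a+\mu m+T\le K\sqrt L$.
Next fix $\eta\in(0,1/4)$ with $(s/\vartheta)^2\le1-2\eta$ and $(4K^2+3)\eta\le\zeta/2$.
Finally fix $C>1$ with $K^2/(C-1)^2\le\eta$.

\subsection{Chains of records}

A \emph{chain} is a random sequence $X=(x_1,\dots,x_{m+1})$ in $\mathbb{H}$, generated as follows.
The record $x_1$ is uniform, and $x_1=x_2=\dots=x_{m_0+1}$.
For $j>m_0$, the record $x_{j+1}$ is obtained from $x_j$ by flipping the sign of each coordinate
independently with probability $(1-\rho)/2$.
Only $x_1,\dots,x_m$ will enter the data set, and we write $f(X)=x_1+\dots+x_m$.

Let $\mc{F}_j$ be the $\sigma$-field generated by $x_{j+1},\dots,x_{m+1}$.
The flips that lead from $x_1$ to $x_{j+1}$ are independent of $\mc{F}_j$.
In particular, $\E[x_j\mid\mc{F}_j]=\rho x_{j+1}$ for $j>m_0$.
For $m_0\le j\le m$ define
\[
v_j=ax_1+\mu(x_1+\dots+x_j)-Tx_{j+1},\qquad V_j=(j-m_0)(2\mu T+\mu^2).
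\]
We have $v_{m_0}=0$ and $v_j-v_{j-1}=(T+\mu)(x_j-\rho x_{j+1})$.
Given $\mc{F}_j$, each coordinate of this increment has mean zero and variance
$(T+\mu)^2(1-\rho^2)/d=(2\mu T+\mu^2)/d$.
The increments are thus martingale differences in reverse time. We obtain:
\begin{enumerate}[label=\roman*),noitemsep]
\item given $\mc{F}_j$, the coordinates of $v_j$ are independent, with mean zero and variance
$V_j/d$;
\item $\E\ip{v_j}{ax_1+\mu f(X)}=V_j$, because $ax_1+\mu f(X)-v_j$ is $\mc{F}_j$-measurable;
\item all coordinates of $v_j$ and of $\mu f(X)$ are at most $K\sqrt{L/d}=o(1)$ in absolute value.
Hence $|v_j|\le K\sqrt L$ and $V_j\le K^2L$.
\end{enumerate}

For $g\in\R^d$ we say that $(X,g)$ \emph{passes the test} if $|g|^2\le(1+\eta)d$,
$|g|_\infty\le C+1$ and
\[
\ip{v_j}{g}\ge V_j-(3K^2+3)\eta L\qquad\text{for all }m_0<j\le m .
\]

Let $N=\lfloor n/m\rfloor$, and take independent chains $X^1,\dots,X^N$.
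Let $D$ consist of the first $m$ records of every chain, and let $D^{-i}$ be $D$ without the
records of chain $i$.
Let $\xi=\sqrt U\chi$, where $U$ is uniform on $[0,1]$ and $\chi$ is uniform on $\{\pm1\}^d$,
independent of each other and of everything else.
Write $\clip$ for coordinatewise truncation to $[-C,C]$, and put
\[
g^i(y)=\clip\big(\mu(y-f(D^{-i}))\big)+\xi .
\]
Let $\mc{E}_i$ be the event that $(X^i,g^i(M(D)))$ passes the test.
We bound its probability from above by privacy and from below by accuracy.

\subsection{Privacy makes the test unlikely to pass}

\begin{lemma}\label{lem:sound}
For every $i$,
\[
\P(\mc{E}_i)\le(m+1)\,\delta\,\exp\big(m_0\eps+(4K^2+3)\eta L\big).
\]
\end{lemma}

\begin{proof}
Write $X=X^i$.
Fix $m_0<j\le m$ and a vector $g$ that satisfies the two norm conditions of the test.
Given $\mc{F}_j$, the form $\ip{v_j}{g}$ is a sum of independent centred terms.
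Their total variance is $V_j|g|^2/d\le(1+\eta)V_j$, and each is bounded by
$\beta=(C+1)K\sqrt{L/d}=o(1)$.
The inequality $e^u\le1+u+e^{|u|}u^2/2$ gives
\[
\E\big[e^{\ip{v_j}{g}}\mid\mc{F}_j\big]\le\exp\big(e^{\beta}(1+\eta)V_j/2\big)
\le\exp\big(V_j/2+\eta K^2L\big).
\]
By Markov's inequality, for every fixed $g\in\R^d$,
\begin{equation}\label{eq:uj}
\P\big((X,g)\text{ passes}\mid\mc{F}_j\big)\le u_j:=\exp\big(-V_j/2+(4K^2+3)\eta L\big).
\end{equation}
For $0\le j\le m_0$ the same bound holds with $u_j:=1$.

Condition on $\xi$ and on the other chains, so that $g^i(\cdot)$ is a fixed function.
For $0\le j\le m$ let $Y_j$ be the output of $M$ on $D^{-i}+x_{j+1}+\dots+x_m$.
Let $\pi_j$ be the probability that $(X,g^i(Y_j))$ passes, and let
\[
\psi_j(y)=\P\big((X,g^i(y))\text{ passes}\mid\mc{F}_j\big)\in[0,u_j].
\]
Let $j<m$. Given $\mc{F}_j$, the inputs of $Y_j$ and $Y_{j+1}$ are fixed neighbouring data sets,
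and each of the two outputs is independent of $x_1,\dots,x_j$.
Therefore $\pi_j=\E\psi_j(Y_j)$ and $\pi_{j+1}=\E\psi_j(Y_{j+1})$.
Apply differential privacy to the sets $\{\psi_j>u\}$, conditionally on $\mc{F}_j$, and integrate
over $0<u<u_j$. This gives
\[
\pi_j\le e^{\eps}\pi_{j+1}+\delta u_j .
\]
Similarly $\pi_m=\E\psi_m(Y_m)\le u_m$. Hence
\[
\pi_0\le e^{m\eps}u_m+\delta\sum_{j<m}e^{j\eps}u_j .
\]
By \eqref{eq:m0}, $j\eps-V_j/2\le m_0\eps-(j-m_0)\lambda$ for $j\ge m_0$.
So $e^{j\eps}u_j\le\exp(m_0\eps+(4K^2+3)\eta L)$ for all $j\le m$.
For $j=m$ there is an extra factor $e^{-(m-m_0)\lambda}\le\delta$.
The lemma follows by averaging over the conditioning.
\end{proof}

\subsection{Many chains are aligned with every direction}

Consider the grid
\[
\mc{G}=\big\{g\in d^{-1/2}\mathbb{Z}^d:\ |g|_\infty\le C+1,\ (1-2\eta)d\le|g|^2\le d\big\}.
\]
It has at most $(2(C+1)\sqrt d+1)^d\le d^d$ points.
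Call a chain $X$ \emph{aligned} with $g$ if
\begin{equation}\label{eq:aligned}
\ip{v_j}{g+\mu f(X)}\ge V_j-(3K^2+1)\eta L\qquad\text{for all }m_0<j\le m .
\end{equation}

\begin{lemma}\label{lem:aligned}
Let $p=\frac12e^{-a^2/2-2a}$.
With probability $1-o(1)$, every $g\in\mc{G}$ has at least $Np/2$ of the chains $X^1,\dots,X^N$
aligned with it.
\end{lemma}

\begin{proof}
Fix $g\in\mc{G}$ and put $r_k=ag_k/\sqrt d$.
Then $\max_k|r_k|=o(1)$ and $\sum_kr_k^2\le a^2$.
Let $\tilde\P$ be the law of a chain tilted by
\[
\frac{d\tilde\P}{d\P}=\frac{e^{a\ip{x_1}{g}}}{\prod_k\cosh r_k}.
\]
Under $\tilde\P$ the $d$ coordinate processes remain independent, and
$\tilde\E x_{1k}=d^{-1/2}\tanh r_k$.
The flips keep their law and remain independent of $x_1$.

Each coordinate $v_{jk}$ is $x_{1k}$ times a function of the flips.
This function has mean $\nu_j:=\E\ip{v_j}{x_1}$, and $|a\nu_j|\le K^2L$. Hence
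\[
\tilde\E\ip{v_j}{g}=\nu_j\sum_k\frac{g_k}{\sqrt d}\tanh r_k
=a\nu_j\frac{|g|^2}{d}\,(1+o(1))\ge a\nu_j-3K^2\eta L .
\]
The variable $\ip{v_j}{\mu f(X)}$ depends only on the flips.
By ii), its mean is $V_j-a\nu_j$ under both laws.
So the left-hand side of \eqref{eq:aligned} has $\tilde\P$-mean at least $V_j-3K^2\eta L$.
It is a sum of $d$ independent terms, each bounded by $(C+2)K\sqrt{L/d}$.
Hoeffding's inequality and a union bound over $j$ give
\[
\tilde\P(X\text{ is not aligned with }g)\le m\exp\Big(-\frac{\eta^2L}{2(C+2)^2K^2}\Big)=o(1).
\]

Under $\tilde\P$, the variable $\log(d\tilde\P/d\P)$ has mean
\[
\sum_k(r_k\tanh r_k-\log\cosh r_k)\le\sum_kr_k^2/2\le a^2/2
\]
and variance at most $a^2$.
By Chebyshev's inequality it is at most $a^2/2+2a$ with probability at least $3/4$.
This also holds trivially when $a=0$.
Changing measure, we get $\P(X\text{ is aligned with }g)\ge p$.
All these estimates are uniform in $g\in\mc{G}$.

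By the Chernoff bound, fewer than $Np/2$ chains are aligned with $g$ with probability at most
$e^{-Np/8}$.
It remains to check that $Np/(d\log d)\to\infty$, after which a union bound over $\mc{G}$ finishes
the proof.
If $\kappa=0$, then $p=1/2$, and this follows from $m=O(L)$ and $n/(dL\log d)\to\infty$.
If $\kappa>0$, it follows from $p=e^{-(\alpha^2/2+o(1))L}$, $\alpha^2/2<\kappa$ and
$n/(d\log d)\ge e^{(\kappa-o(1))L}$.
\end{proof}

\subsection{Accuracy makes the test pass}

\begin{lemma}\label{lem:complete}
We have $N^{-1}\sum_{i=1}^N\P(\mc{E}_i)\ge\eta^2p/10$.
\end{lemma}

\begin{proof}
Let $Z=\mu(M(D)-f(D))$ and $g^0=\clip(Z)+\xi$.
By \eqref{eq:risk}, $\E|Z|^2\le(1-2\eta)d$.
By Markov's inequality, $|Z|^2\le(1-\eta)d$ with probability at least $\eta$.
Given such a $Z$, write
\[
\frac{|g^0|^2}{d}=\Big(\frac{|\clip(Z)|^2}{d}+U\Big)+\frac{2\sqrt U\,\ip{\clip(Z)}{\chi}}{d}.
\]
The bracket lies in $[1-2\eta/3,\,1-\eta/3]$ with probability $\eta/3$.
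The last term has second moment at most $4/d$. So the event
\[
\Omega=\big\{|Z|^2\le d,\ \ (1-\eta)d\le|g^0|^2\le d\big\}
\]
has probability at least $\eta^2/4$.

On $\Omega$, round each coordinate of $g^0$ towards zero to a multiple of $d^{-1/2}$.
The result $\hat g$ satisfies $|\hat g-g^0|\le1$ and lies in $\mc{G}$.
We show that, on $\Omega$, the event $\mc{E}_i$ holds for every chain $X=X^i$ aligned with
$\hat g$. Put
\[
g=g^i(M(D))=\clip\big(Z+\mu f(X)\big)+\xi .
\]
Then $|g|_\infty\le C+1$.
Also $|g|\le|g^0|+\mu|f(X)|\le\sqrt d+K\sqrt L$, so $|g|^2\le(1+\eta)d$.

By iii), the vector $g-g^0-\mu f(X)$ vanishes in all coordinates with $|Z_k|\le C-1$.
There are at most $d/(C-1)^2$ other coordinates.
In each of them it is bounded by $K\sqrt{L/d}$, because clipping is monotone and $1$-Lipschitz.
Therefore
\[
\big|\ip{v_j}{g-g^0-\mu f(X)}\big|\le\frac{K^2L}{(C-1)^2}\le\eta L,\qquad
\big|\ip{v_j}{g^0-\hat g}\big|\le K\sqrt L\le\eta L .
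\]
Together with \eqref{eq:aligned} for $\hat g$, this gives
$\ip{v_j}{g}\ge V_j-(3K^2+3)\eta L$ for all $m_0<j\le m$. So $\mc{E}_i$ holds.

The event in Lemma~\ref{lem:aligned} covers all points of $\mc{G}$ at once, so it applies to the
data-dependent point $\hat g$.
Hence, with probability at least $\eta^2/4-o(1)\ge\eta^2/5$, at least $Np/2$ of the events
$\mc{E}_i$ hold. Taking expectations proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Combine Lemmas~\ref{lem:sound} and~\ref{lem:complete}, take logarithms and divide by $L$.
Using $m=O(L)$, $a=\alpha\sqrt L$ and \eqref{eq:m0}, we obtain as $\delta\to0$
\[
-\frac{\alpha^2}{2}\le-1+(t-\alpha)\vartheta+(4K^2+3)\eta .
\]
This says that $\zeta\le(4K^2+3)\eta\le\zeta/2$, which contradicts \eqref{eq:gap}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Since $\log d=o(L)$, we have $L^{-1}\log(n/(d\log d))\to\kappa$.
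Theorems~\ref{thm:lower} and~\ref{thm:upper} then give
\[
(c(\kappa)-o(1))L/\eps^2\le R(\mathbb{H})\le R(\mathbb{B})\le(c(\kappa)+o(1))L/\eps^2 .
\]
\qed

\end{document}
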